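\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\pd}{\partial}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\kin}{k_{\mathrm{in}}}
\newcommand{\kout}{k_{\mathrm{out}}}
\newcommand{\rin}{r_{\mathrm{in}}}
\newcommand{\rout}{r_{\mathrm{out}}}
\newcommand{\trin}{\tilde r_{\mathrm{in}}}
\newcommand{\trout}{\tilde r_{\mathrm{out}}}
\DeclareMathOperator{\arccot}{arccot}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Sharp ball comparison for volume preserving flow in $S^{n+1}$]{Sharp ball comparison for volume preserving mean curvature flow in the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

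\begin{document}

\begin{abstract}
We prove that volume preserving mean curvature flow takes every smooth closed convex hypersurface of the round sphere, of any dimension, to a geodesic sphere, although it does not preserve convexity (Huisken, J. Reine Angew. Math., 1987). What it does preserve is a sharp two-point condition: at each point, the radii of the inscribed and circumscribed tangent balls differ by at most $\pi/2$. The same condition yields a sharp convergence theorem for the unconstrained flow.
\end{abstract}

\maketitle

\section{Introduction}

Volume preserving mean curvature flow moves a closed hypersurface $\Sigma_t$ in the direction of steepest descent for area, subject to the enclosed volume being fixed:
\begin{equation}\label{eq:VPMCF}
\pd_tX=(h-H)\nu\,,\qquad h(t)=\frac{1}{|\Sigma_t|}\int_{\Sigma_t}H\,.
\end{equation}
In Euclidean space, uniformly convex initial data stay convex and converge to round spheres, by theorems of Gage \cite{Gage86} for curves and Huisken \cite{HuiskenVP} in higher dimensions. In hyperbolic space, there are corresponding results for horospherically convex hypersurfaces \cite{CM} and for those of positive sectional curvature \cite{ACW}.

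In the round sphere, Huisken \cite{HuiskenVP} pointed out that convexity can be lost: a nearly equatorial piece of a convex hypersurface is pushed across the equator by the nonlocal term. As far as we know, the long-time behaviour of convex initial data has remained open since then, even for curves. Convergence is known for data which are close to round in a suitable sense \cite{AF,XLZ}. For general convex data, the difficulty has been avoided by changing the equation: Guan--Li \cite{GL} use a local flow, and Cabezas-Rivas--Scheuer \cite{CS} weight the nonlocal term so as to preserve convexity. We settle the problem for the flow \eqref{eq:VPMCF} itself.

\begin{theorem}\label{thm:convex}
Let $\Sigma_0\subset S^{n+1}$, $n\ge1$, be a smooth closed convex hypersurface. The volume preserving mean curvature flow starting from $\Sigma_0$ exists and is embedded for all $t\ge0$, and converges smoothly and exponentially fast as $t\to\infty$ to a geodesic sphere enclosing the same volume.
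\end{theorem}

Here \emph{convex} means connected, embedded, and lying on the inner side of each tangent great sphere. Strict convexity is not required.

Theorem \ref{thm:convex} is a special case of a sharp result. Let $\Sigma=\pd\Omega\subset S^{n+1}$ be closed, connected and embedded. Among the geodesic balls which are tangent to $\Sigma$ at $x$ with the same outward normal as $\Omega$, let $\rin(x)$ be the radius of the largest one contained in $\Omega$, and $\rout(x)$ the radius of the smallest one containing $\Omega$. We call
\[
w:=\rout-\rin\in[0,\pi)
\]
the \emph{gap} of $\Sigma$. It does not depend on which side of $\Sigma$ is called $\Omega$. Convex hypersurfaces have $0<\rin\le\rout\le\frac\pi2$, and so $w<\frac\pi2$. The \emph{Clifford products}, that is, the hypersurfaces congruent to $S^p(\cos a)\times S^{n-p}(\sin a)$ with $0<p<n$ and $0<a<\frac\pi2$, have $w\equiv\frac\pi2$.

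\begin{theorem}\label{thm:main}
Let $\Sigma_0\subset S^{n+1}$, $n\ge1$, be a smooth, closed, connected, embedded hypersurface with $w\le\frac\pi2$ which is not a Clifford product.
\begin{enumerate}
\item[(a)] The conclusions of Theorem \ref{thm:convex} hold.
\item[(b)] The mean curvature flow starting from $\Sigma_0$ either contracts to a round point in finite time, or exists for all time and converges smoothly to a great sphere.
\end{enumerate}
\end{theorem}

For $n\ge2$, the constant $\frac\pi2$ cannot be increased in either part. Any larger constant admits all small perturbations of the Clifford products, and these are not diffeomorphic to spheres. Part (b) may be compared with Huisken's theorem \cite{HuiskenSphere}, which draws the same conclusion from a pointwise pinching condition. For $n=1$, part (b) is known without any hypothesis on the gap \cite{Gage90,Grayson}.

Our argument is in the spirit of the work of Bryan--Langford--Zhu \cite{BLZ} on curve shortening flow on $S^2$, which extends that of Andrews--Bryan \cite{AB} in the plane. (Distance comparison for plane curves with a nonlocal forcing term is due to Dittberner \cite{Dittberner}.) The idea of \cite{BLZ} is to measure a spherical curve by its chords in the surrounding \emph{Euclidean} space, so that all circles, small or great, have the same normalised profile. A two-point maximum principle then gives an estimate which is exact on every possible limit, and which controls the curvature as the two points merge. For \eqref{eq:VPMCF}, we need one more property: the quantity being estimated should not see the nonlocal term. The gap has all of these features. It is computed from Euclidean chords, it vanishes on every geodesic sphere, and it is unchanged on passing to a nearby parallel hypersurface.

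In place of the chord-arc ratio, we use the two-point function of Andrews \cite{Andrews12}. Its extrema were studied under curvature flows in \cite{ALM,AL} and, in the sphere, in \cite{AHLW}. The gradient term on which our argument depends was found by Brendle \cite{BrendleLawson,BrendleInscribed}. Our Lemma \ref{lem:variation} is their computation with a forcing term added. The new point is that, once the extrema are converted to radii and subtracted, the forcing cancels and every remaining term has a favourable sign as long as $w\le\frac\pi2$. The pointwise counterpart of this condition is nonnegative sectional curvature. In that sense, our estimate is a two-point version of the pinching estimate of Andrews \cite{Andrews02} for positively curved surfaces in $S^3$, which was obtained for a specially chosen fully nonlinear flow.

We set up the two-point function in Section \ref{sec:prelim} and prove in Section \ref{sec:gap} that the gap decays exponentially, whatever the forcing term. In Section \ref{sec:curv}, we combine this with the volume constraint to bound the curvature. Convergence is deduced in Section \ref{sec:conv}.

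\section{Preliminaries}\label{sec:prelim}

Let $M$ be a closed connected $n$-manifold and $X:M\times[0,T)\to S^{n+1}\subset\R^{n+2}$ a smooth family of embeddings. Let $\Omega_t$ be one of the two components of the complement of $\Sigma_t=X(M,t)$, chosen continuously in $t$, and let $\nu$ be its outward unit normal. We write $g$ for the induced metric, $W=d\nu$ for the shape operator, $A=g(W\cdot,\cdot)$ for the second fundamental form, $\kappa_1\le\dots\le\kappa_n$ for the principal curvatures and $H$ for their sum. The boundary of a ball of radius $r$ then has $\kappa_i=\cot r$. We let $\arccot$ take values in $(0,\pi)$, and put
\[
\rho_i:=\arccot\kappa_i\,.
\]

Until the end of Section \ref{sec:gap}, we assume only that
\begin{equation}\label{eq:flow}
\pd_tX=(h(t)-H)\nu
\end{equation}
for some smooth function $h$ of time. Since $\Delta X=-H\nu-nX$, $\Delta\nu=\nabla H-|A|^2\nu-HX$ and $\pd_t\nu=\nabla H-(h-H)X$, we have
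\begin{equation}\label{eq:evolve X}
\heat X=h\nu+nX\,,\qquad\heat\nu=|A|^2\nu+(2H-h)X\,.
\end{equation}
The variation formula $\pd_tW=\nabla^2H+(H-h)(W^2+I)$ and Simons' identity $\Delta W=\nabla^2H+H(W^2-I)-(|A|^2-n)W$ give
\begin{equation}\label{eq:evolve W}
\heat W=(|A|^2-n)W+2HI-h(W^2+I)\,.
\end{equation}
On a totally geodesic piece, \eqref{eq:evolve W} reads $\pd_tW=-hI$. This is how convexity is lost.

For $x\ne y$, and suppressing $t$, define
\begin{equation}\label{eq:k}
D(x,y):=\tfrac12|X(x)-X(y)|^2=1-\inner{X(x)}{X(y)}\,,\qquad k(x,y):=-\frac{\inner{\nu(x)}{X(y)}}{D(x,y)}\,,
\end{equation}
and set
\[
\kin(x):=\sup_{y\ne x}k(x,y)\,,\qquad\kout(x):=\inf_{y\ne x}k(x,y)\,.
\]
For $r\in(0,\pi)$, let $B_x(r)$ be the open geodesic ball of radius $r$ centred at the point $\cos r\,X(x)-\sin r\,\nu(x)$. These are the tangent balls of the introduction. They increase with $r$, and
\begin{equation}\label{eq:ball}
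\inner{X(y)}{\cos r\,X(x)-\sin r\,\nu(x)}-\cos r=D(x,y)\sin r\,\big(k(x,y)-\cot r\big)\,.
\end{equation}
Thus $X(y)$ lies inside, on or outside $\pd B_x(r)$ according as $k(x,y)-\cot r$ is positive, zero or negative.

\begin{lemma}[Cf. \cite{ALM,AHLW}]\label{lem:basic}
The functions $\kin$ and $\kout$ are finite and continuous on $M\times[0,T)$. At any point, each of them is either a principal curvature or equal to $k(x,y)$ for some $y\ne x$. Moreover, $\rin=\arccot\kin$, $\rout=\arccot\kout$, and
\begin{equation}\label{eq:sandwich}
\rin\le\rho_i\le\rout\,,\qquad B_x(\rin(x))\subset\Omega_t\subset B_x(\rout(x))\,.
\end{equation}
\end{lemma}\begin{proof}
Let $u\in T_xM$ be a unit vector. Along the geodesic $s\mapsto\exp_x(su)$ of $M$, we have, at $s=0$,
\[
X'=u\,,\quad X''=-A(u,u)\nu-X\,,\quad X'''=-\nabla A(u,u,u)\nu-A(u,u)Wu-u\,.
\]
Hence
\begin{equation}\label{eq:expansion}
k(x,\exp_x(su))=A(u,u)+\tfrac s3\nabla A(u,u,u)+O(s^2)\,,
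\end{equation}
uniformly in $(x,u)$ and locally uniformly in $t$. So $k$ extends continuously to the compact fibre bundle over $M$ obtained from $M\times M$ by replacing the diagonal with the bundle of tangent directions. This gives the first two claims, and shows that $\kout\le\kappa_i\le\kin$.

By \eqref{eq:ball}, the connected set $B_x(r)$ misses $\Sigma_t$ exactly when $\cot r\ge\kin(x)$, and it then lies in $\Omega_t$. Likewise, the complement of its closure misses $\Sigma_t$ exactly when $\cot r\le\kout(x)$, and it then lies outside $\Omega_t$. The remaining claims follow.
\end{proof}

Note that $w\le\frac\pi2$ is equivalent to $\kin\kout\ge-1$. On a Clifford product, $k(x,y)$ is a convex combination of the two principal curvatures $\cot a$ and $-\tan a$, so equality holds there.

Exchanging the two sides of $\Sigma_t$ changes the signs of $k$, $H$ and $h$, and replaces $(\rin,\rout)$ by $(\pi-\rout,\pi-\rin)$. Finally, if $R$ is the radius of a ball with the same volume as $\Omega_t$, then \eqref{eq:sandwich} gives
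\begin{equation}\label{eq:volume radius}
R-w\le\rin\le R\le\rout\le R+w\,.
\end{equation}
A small gap therefore forces every principal curvature to be close to $\cot R$.

\section{The gap estimate}\label{sec:gap}

The functions $\rin$ and $\rout$ need not be smooth. We shall apply the maximum principle to smooth functions which touch them from the appropriate side.

\subsection{Tangent spaces at a point of contact}

When an extremum of $k(x,\cdot)$ is attained off the diagonal, the two tangent spaces are mirror images in $\R^{n+2}$.

\begin{lemma}\label{lem:reflection}
Suppose that $y_0\ne x_0$ and that $k_0:=k(x_0,y_0)$ equals $\kin(x_0)$ or $\kout(x_0)$. Write $X=X(x_0)$, $Y=X(y_0)$, $\nu=\nu(x_0)$, $\nu'=\nu(y_0)$ and $D=D(x_0,y_0)$. Then the reflection
\[
\mathcal Rv:=v-D^{-1}\inner{v}{X-Y}(X-Y)
\]
takes $X$ to $Y$ and $\nu$ to $\nu'$. In particular,
\begin{equation}\label{eq:normals}
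\inner{\nu}{Y}=\inner{\nu'}{X}=-k_0D\,,\qquad\inner{\nu}{\nu'}=1-k_0^2D\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\arccot k_0$. The point $Y$ lies on the boundaries of both $B_{x_0}(r)$ and $\Omega_t$, and one of these sets contains the other. So they have the same outward normal at $Y$. Computing the centre of the ball from $X$ and from $Y$ gives $k_0X-\nu=k_0Y-\nu'$. Hence $\nu'=\nu-k_0(X-Y)=\mathcal R\nu$. The other claims follow from \eqref{eq:k}.
\end{proof}

\subsection{Variation of $k$}

\begin{lemma}[Cf. \cite{AHLW,BrendleInscribed}]\label{lem:variation}
Fix $(x_0,t_0)$, let $k_0$ be either $\kin(x_0,t_0)$ or $\kout(x_0,t_0)$, and let $\{e_i\}$ be an orthonormal basis of principal directions there. There is a smooth function $\tilde k$, defined near $(x_0,t_0)$ and satisfying $\kout\le\tilde k\le\kin$, and there is a vector $q\in\R^n$, such that
\begin{gather}
\tilde k=k_0\,,\qquad\nabla_i\tilde k=(k_0-\kappa_i)q_i\,,\label{eq:Dk}\\
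\heat\tilde k=(|A|^2-n)k_0+2H-h(1+k_0^2)-2\sum_i(k_0-\kappa_i)q_i^2\label{eq:heat k}
\end{gather}
at $(x_0,t_0)$. If $k_0$ is not a principal curvature, then there is a point $y_0\ne x_0$ with $k(x_0,y_0)=k_0$ and
\begin{equation}\label{eq:size of q}
|q|^2=\frac{2}{D(x_0,y_0)}-1-k_0^2\,.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Case 1}: $k_0$ is not a principal curvature. By Lemma \ref{lem:basic}, $k_0=k(x_0,y_0)$ for some $y_0\ne x_0$. With the notation of Lemma \ref{lem:reflection}, put
\[
q_i:=D^{-1}\inner{e_i}{Y}\,,\qquad f_i:=\mathcal Re_i=e_i+q_i(X-Y)\,.
\]
Then $\{f_i\}$ is an orthonormal basis of $T_{y_0}M$, and
\begin{equation}\label{eq:frames}
\inner{f_i}{X}=Dq_i\,,\qquad\inner{f_i}{\nu}=k_0Dq_i\,,\qquad\inner{f_i}{e_i}=1-Dq_i^2\,.
\end{equation}
Since $Y=(1-D)X+D\sum_iq_ie_i-k_0D\nu$ is a unit vector, \eqref{eq:size of q} holds.

Let $\psi:=\exp_{y_0}\circ\,\mathcal R\circ\exp_{x_0}^{-1}$, where the exponential maps are those of $g(t_0)$, and define
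\[
\tilde k(x,t):=k(x,\psi(x),t)\,.
\]
Clearly $\kout\le\tilde k\le\kin$. We now regard $Y=X(\psi(x),t)$, $D=1-\inner XY$ and $N:=-\inner\nu Y=\tilde kD$ as functions of $(x,t)$. Since $\psi$ identifies normal coordinates at $x_0$ with normal coordinates at $y_0$, we have $\nabla_iY=f_i$ and $\heat Y=h\nu'+nY$ at $(x_0,t_0)$. At this point, \eqref{eq:frames} gives
\[
\nabla_iD=-2Dq_i\,,\qquad\nabla_iN=-(\kappa_i+k_0)Dq_i\,,
\]
and \eqref{eq:Dk} follows. Next, by \eqref{eq:evolve X}, \eqref{eq:normals} and \eqref{eq:frames},
\begin{align*}
\heat D&=2hk_0D-2n(1-D)+2\sum_i\inner{e_i}{f_i}=2D\big(hk_0+n-|q|^2\big)\,,\\
\heat N&=|A|^2k_0D-(2H-h)(1-D)-h(1-k_0^2D)+nk_0D+2\sum_i\kappa_i\inner{e_i}{f_i}\\
&=D\Big((|A|^2+n)k_0+2H-h+hk_0^2-2\sum_i\kappa_iq_i^2\Big)\,.
\end{align*}
Substituting these into
\[
D\heat\tilde k=\heat N-k_0\heat D+2\inner{\nabla\tilde k}{\nabla D}
\]
yields \eqref{eq:heat k}.

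\textbf{Case 2}: $k_0=\kappa_j$ for some $j$. Let $E$ be the $k_0$-eigenspace of $W$. For each unit vector $u\in E$, the left-hand side of \eqref{eq:expansion} stays on one side of $k_0=A(u,u)$ for both signs of $s$. So $\nabla A(u,u,u)=0$. The tensor $\nabla A$ is totally symmetric by the Codazzi equation, and therefore vanishes on $E\times E\times E$. We may thus write
\[
\nabla_iA_{jj}=(k_0-\kappa_i)q_i\,,\qquad\text{with }q_i=0\text{ whenever }\kappa_i=k_0\,.
\]
As $q_j=0$, there is a $g(t_0)$-unit vector field $V$ near $x_0$ such that $V=e_j$, $\nabla_jV=\sum_iq_ie_i$ and $\nabla_lV=0$ for $l\ne j$ at $x_0$. Keeping $V$ fixed in time, define
\[
\tilde k:=\frac{A(V,V)}{g(V,V)}=k_0+\frac{g((W-k_0I)V,V)}{g(V,V)}\,.
\]
This lies between $\kappa_1$ and $\kappa_n$, and hence between $\kout$ and $\kin$. Since $(W-k_0I)V=0$ at $(x_0,t_0)$, we find there that $\nabla_i\tilde k=\nabla_iA_{jj}$, $\pd_t\tilde k=g((\pd_tW)e_j,e_j)$ and
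\[
\Delta\tilde k=\Delta A_{jj}+4\sum_iq_i\nabla_jA_{ij}+2\sum_i(\kappa_i-k_0)q_i^2=\Delta A_{jj}+2\sum_i(k_0-\kappa_i)q_i^2\,.
\]
The claim now follows from \eqref{eq:evolve W}.
\end{proof}

\subsection{The differential inequalities}

We now pass from curvatures to radii. Let $\tilde r:=\arccot\tilde k$ and $r:=\arccot k_0$. At $(x_0,t_0)$, the chain rule gives
\[
\heat\tilde r=-\frac{\heat\tilde k}{1+k_0^2}-2k_0|\nabla\tilde r|^2\,.
\]
By \eqref{eq:Dk},
\begin{equation}\label{eq:vanishing}
\nabla_i\tilde r=0\quad\text{whenever}\quad\rho_i=r\,.
\end{equation}
For the other indices, $\frac{1+k_0^2}{k_0-\kappa_i}-k_0=\frac{1+k_0\kappa_i}{k_0-\kappa_i}=\cot(\rho_i-r)$. So \eqref{eq:heat k} becomes
\begin{equation}\label{eq:heat r}
\heat\tilde r=h-F+2\sum_{\rho_i\ne r}\cot(\rho_i-r)(\nabla_i\tilde r)^2\,,\qquad F:=\sum_i\frac{(\kappa_i^2-1)k_0+2\kappa_i}{1+k_0^2}\,.
\end{equation}
The coefficient of $h$ no longer depends on $r$. Note also that \eqref{eq:vanishing} comes from the global inclusions in \eqref{eq:sandwich}. For the principal radius $\rho_n$ itself, the chain rule would leave an extra term $-2\kappa_n(\nabla_n\rho_n)^2$, whose sign is unfavourable when $\kappa_n>0$.

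We record two expressions for $F$. The first follows from the identities $\kappa_i^2-1=(1+\kappa_i^2)\cos2\rho_i$ and $2\kappa_i=(1+\kappa_i^2)\sin2\rho_i$, and the second by expanding the square:
\begin{equation}\label{eq:F}
F=H-\frac12\sum_i(1+\kappa_i^2)\sin2(\rho_i-r)\,,\qquad k_0F=|A|^2-\sum_i\frac{(k_0-\kappa_i)^2}{1+k_0^2}\,.
\end{equation}

Let $\trin$ and $\trout$ be the functions $\tilde r$ obtained from $k_0=\kin(x_0,t_0)$ and $k_0=\kout(x_0,t_0)$, respectively, and let $\tilde w:=\trout-\trin$. Near $(x_0,t_0)$,
\begin{equation}\label{eq:support}
\trin\ge\rin\,,\qquad\trout\le\rout\,,\qquad\tilde w\le w\,,
\end{equation}
with equality at $(x_0,t_0)$. From now on, a tilde always refers to this construction at the point under consideration. Put
\[
a_i:=\rho_i-\rin\ge0\,,\qquad b_i:=\rout-\rho_i\ge0\,,
\]
so that $a_i+b_i=w$. Subtracting the two instances of \eqref{eq:heat r}, we obtain
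\begin{equation}\label{eq:heat w}
\begin{split}
\heat\tilde w={}&-\frac12\sum_i(1+\kappa_i^2)(\sin2a_i+\sin2b_i)\\
&-2\sum_{a_i>0}\cot a_i\,(\nabla_i\trin)^2-2\sum_{b_i>0}\cot b_i\,(\nabla_i\trout)^2\,.
\end{split}
\end{equation}

\begin{proposition}\label{prop:inequalities}
If $w(x_0,t_0)\le\frac\pi2$, then, at $(x_0,t_0)$,
\begin{equation}\label{eq:w inequality}
\heat\tilde w\le-(|A|^2+n)\sin w\cos w\,.
\end{equation}
If, in addition, $\kin(x_0,t_0)\ge0$, then
\begin{equation}\label{eq:r inequality}
\kin\heat\trin\ge h\kin-|A|^2\,.
\end{equation}
\end{proposition}

\begin{proof}
Since $a_i,b_i\le\frac\pi2$, all of the cotangents in \eqref{eq:heat w} are nonnegative. Since $|a_i-b_i|\le w<\pi$,
\begin{equation}\label{eq:trig}
\tfrac12(\sin2a_i+\sin2b_i)=\sin w\cos(a_i-b_i)\ge\sin w\cos w\,.
\end{equation}
This proves \eqref{eq:w inequality}. In the same way, \eqref{eq:heat r} gives $\heat\trin\ge h-F$, and \eqref{eq:r inequality} follows from the second identity in \eqref{eq:F}.
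\end{proof}

\subsection{Decay of the gap}

\begin{theorem}\label{thm:gap}
Let $X$ be an embedded solution to \eqref{eq:flow}, with any forcing term $h(t)$. If $w_0:=\max_Mw(\cdot,0)<\frac\pi2$, then $w\le w_0$ and
\begin{equation}\label{eq:gap}
\tan w\le\e^{-nt}\tan w_0\quad\text{on }M\times[0,T)\,.
\end{equation}
\end{theorem}

\begin{proof}
Given $\Lambda>\tan w_0$ and $\lambda\in(0,n)$, let $\beta(t):=\arctan(\Lambda\e^{-\lambda t})\in(0,\frac\pi2)$. We claim that $w<\beta$. If not, then equality holds for the first time at some $(x_0,t_0)$ with $t_0>0$. By \eqref{eq:support}, $\tilde w-\beta$ vanishes at $(x_0,t_0)$ and is nonpositive nearby for $t\le t_0$. So, by \eqref{eq:w inequality},
\[
-\lambda\sin\beta\cos\beta=\beta'\le\heat\tilde w\le-n\sin\beta\cos\beta\,,
\]
which is false. Now let $\Lambda\to\tan w_0$ and $\lambda\to n$.
\end{proof}

The borderline case, which is not needed for Theorem \ref{thm:convex}, reduces to the strict one.

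\begin{proposition}\label{prop:borderline}
Let $X$ be an embedded solution to \eqref{eq:flow} with $w(\cdot,0)\le\frac\pi2$. Either $\Sigma_0$ is a Clifford product, or $\max_Mw(\cdot,t)<\frac\pi2$ for some $t\in(0,T)$.
\end{proposition}

\begin{proof}
Choose $t_1\in(0,T)$ so that $w\le\frac{2\pi}3$ on $M\times[0,t_1]$. We first estimate the gradient terms in \eqref{eq:heat w} on this set. Those with index $i$ are nonpositive unless $a_i$ or $b_i$ exceeds $\frac\pi2$. Suppose that $a_i>\frac\pi2$. Then $-\cot a_i\le\frac1{\sqrt3}$, and either $\cot b_i\ge\sqrt3$, or else $b_i=0$ and $\nabla_i\trout=0$. Since $(\nabla_i\trin)^2\le2(\nabla_i\trout)^2+2(\nabla_i\tilde w)^2$, the gradient terms with index $i$ sum to at most $3(\nabla_i\tilde w)^2$. The case $b_i>\frac\pi2$ is symmetric. Hence, by \eqref{eq:trig},
\[
\heat\tilde w\le-(|A|^2+n)\sin w\cos w+3|\nabla\tilde w|^2\,.
\]
Let $U:=\e^{3(w-\pi/2)}-1$, and define $\tilde U$ from $\tilde w$ in the same way. Then $\heat\tilde U\le C|U|$ at every point of $M\times[0,t_1]$, for some constant $C>0$. Comparing $U$ with $\varepsilon\e^{2Ct}$, as in the previous proof, shows that $U\le0$. Consequently, $\heat(\e^{Ct}\tilde U)\le0$.

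Suppose that $U(\cdot,s)\not\equiv0$ for some $s<t_1$. Let $\varphi$ solve $\heat\varphi=0$ on $[s,t_1]$, with smooth initial data satisfying $\e^{Cs}U(\cdot,s)\le\varphi(\cdot,s)\le0$ and $\varphi(\cdot,s)\not\equiv0$. Comparison with $\varphi+\varepsilon(1+t)$ gives $\e^{Ct}U\le\varphi$, and $\varphi(\cdot,t_1)<0$ by the strong maximum principle. So $w(\cdot,t_1)<\frac\pi2$.

Otherwise, $w\equiv\frac\pi2$ on $M\times[0,t_1]$. At any point with $0<t_0<t_1$, the function $\tilde w$ then has a local maximum, so $\nabla\trin=\nabla\trout$ and $\heat\tilde w\ge0$. Every term on the right of \eqref{eq:heat w} must therefore vanish. In particular, each $\rho_i$ equals $\rin$ or $\rout$, and \eqref{eq:vanishing} gives $\nabla\trin=\nabla\trout=0$. Since $\trout-\frac\pi2\le\rin\le\trin$, the function $\rin(\cdot,t_0)$ is differentiable with zero gradient at every point, and hence constant. So $\Sigma_{t_0}$ has constant principal curvatures, at most two of them distinct. Letting $t_0\to0$, the same holds for $\Sigma_0$. By Cartan's classification \cite{Cartan}, such a hypersurface is a geodesic sphere or a Clifford product, and geodesic spheres have $w\equiv0$.
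\end{proof}

\section{The curvature estimate}\label{sec:curv}

By \eqref{eq:volume radius}, the gap estimate controls the curvature under \eqref{eq:VPMCF} at all sufficiently large times. To rule out earlier singularities, we use the term $|A|^2$ in \eqref{eq:w inequality}. Wherever $\rin$ is small, the volume constraint keeps $w$ away from zero, so this term can absorb the corresponding one in \eqref{eq:r inequality}. Some extra care is needed because we do not know that $h\ge0$.

\begin{proposition}\label{prop:curvature}
Let $X$ be an embedded solution to \eqref{eq:VPMCF} with $w_0<\frac\pi2$. There is a constant $C$, depending only on $\Sigma_0$, such that $|k(x,y,t)|\le C$ for all $x\ne y$ and $t\in[0,T)$. In particular, $|\kappa_i|\le C$.
\end{proposition}

\begin{proof}
The volume fraction $v:=|\Omega_t|/|S^{n+1}|$ and the radius $R$ in \eqref{eq:volume radius} are independent of $t$. Exchanging sides if necessary, we may assume that $R\le\frac\pi2$. Let $m:=\tan w_0$. Theorem \ref{thm:gap} and \eqref{eq:volume radius} give $\rout\le\frac\pi2+w_0$, so that
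\begin{equation}\label{eq:lower bounds}
\kout\ge-m\qquad\text{and hence}\qquad h\ge-nm\,.
\end{equation}
It remains to bound $\kin$ from above. Define
\[
G:=\Lambda w-\log\sin\rin=\Lambda w+\tfrac12\log(1+\kin^2)\,,\qquad\Lambda:=\frac{2}{\sin\frac R2\cos w_0}\,,
\]
and
\[
K:=\max\Big\{\cot\tfrac R2\,,\;4nm\,,\;\frac{1+8nm}{\pi^2v^2}\Big\}\ge1\,.
\]
Fix $t_1<T$, and suppose that the maximum of $G$ over $M\times[0,t_1]$ is attained at $(x_0,t_0)$ with $t_0>0$. We claim that $k_0:=\kin(x_0,t_0)\le K$. As $k_0\ge-m\ge-K$, this will give
\[
\tfrac12\log(1+\kin^2)\le G\le\max\Big\{\max_MG(\cdot,0)\,,\;\tfrac\pi2\Lambda+\tfrac12\log(1+K^2)\Big\}\,,
\]
which proves the proposition.

Suppose instead that $k_0>K$. At $(x_0,t_0)$ we then have $\rin<\frac R2$, so that $\frac R2\le w\le w_0$ and $\Lambda\sin w\cos w\ge2$. The smooth function $\tilde G:=\Lambda\tilde w-\log\sin\trin$ touches $G$ from below there. Write $\tilde k=\cot\trin$. Proposition \ref{prop:inequalities} gives
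\begin{align*}
0\le\heat\tilde G&=\Lambda\heat\tilde w-k_0\heat\trin-(1+k_0^2)|\nabla\trin|^2\\
&\le-|A|^2-hk_0-\frac{|\nabla\tilde k|^2}{1+k_0^2}\,.
\end{align*}
By \eqref{eq:lower bounds} and the choice of $K$,
\begin{equation}\label{eq:at maximum}
|A|^2+\frac{|\nabla\tilde k|^2}{1+k_0^2}\le nmk_0<\frac{k_0^2}{4}\,.
\end{equation}
So $k_0-\kappa_i>\frac{k_0}{2}$ for every $i$. Since $k_0\ge1$, \eqref{eq:Dk} and \eqref{eq:at maximum} imply that
\begin{equation}\label{eq:q upper}
|q|^2\le8nmk_0\,.
\end{equation}

Since $k_0$ is not a principal curvature, Lemma \ref{lem:variation} provides a second point of contact $y_0$. Let $\alpha\in(0,\pi]$ be the angle between $\nu(x_0)$ and $\nu(y_0)$. By \eqref{eq:normals}, $k_0^2D=2\sin^2\frac\alpha2$, so \eqref{eq:size of q} reads
\begin{equation}\label{eq:q lower}
|q|^2=k_0^2\cot^2\tfrac\alpha2-1\,.
\end{equation}
Also by \eqref{eq:normals}, $\kin(y_0)\ge k(y_0,x_0)=k_0>m$. Thus $\rin<\frac\pi2-w_0$, and hence $\rout<\frac\pi2$, at both $x_0$ and $y_0$. It follows that $\Omega_{t_0}$ lies in both of the hemispheres $B_{x_0}(\frac\pi2)$ and $B_{y_0}(\frac\pi2)$. Their intersection has volume fraction $\frac{\pi-\alpha}{2\pi}$, so
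\[
\cot\tfrac\alpha2=\tan\tfrac{\pi-\alpha}{2}\ge\tfrac{\pi-\alpha}2\ge\pi v\,.
\]
Combining this with \eqref{eq:q upper} and \eqref{eq:q lower}, we obtain
\[
\pi^2v^2k_0^2\le1+8nmk_0\le(1+8nm)k_0\,,
\]
which contradicts $k_0>K$.
\end{proof}

\section{Convergence to a geodesic sphere or a round point}\label{sec:conv}

We now prove Theorem \ref{thm:main}, and with it Theorem \ref{thm:convex}. Let $X$ be the solution to \eqref{eq:VPMCF} or to mean curvature flow starting from $\Sigma_0$, and let $[0,T)$ be the maximal interval on which it is smooth and embedded. By Proposition \ref{prop:borderline}, we may assume, after a shift in time, that $w_0<\frac\pi2$. The following lemma collects the standard continuation and convergence arguments (cf. \cite{HuiskenVP}).

\begin{lemma}\label{lem:continuation}
If $|k|$ is bounded on $[0,T)$, then $T=\infty$. If, in addition,
\[
|W-\cot R\,I|+|h-H|\le C\e^{-nt}
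\]
for some $R\in(0,\pi)$, then $X(\cdot,t)$ converges exponentially fast in every $C^j$ norm to an embedding onto a geodesic sphere of radius $R$.
\end{lemma}

\begin{proof}
The bound on $k$ bounds $A$ and $h$. Since $h$ is constant in space, differentiating \eqref{eq:evolve W} gives
\[
\heat|\nabla^jA|^2\le-2|\nabla^{j+1}A|^2+C_j(1+|\nabla^jA|^2)
\]
once the derivatives of $A$ of order less than $j$ are bounded. Applying the maximum principle to $|\nabla^jA|^2+C_j|\nabla^{j-1}A|^2$ shows, by induction, that each $|\nabla^jA|$ is bounded on $[0,T)$. If $T<\infty$, then integrating \eqref{eq:flow}, $\pd_tg=2(h-H)A$ and their derivatives shows that $X(\cdot,t)$ converges smoothly to an immersion $X_T$. If $T=\infty$ and the decay hypothesis holds, then the metrics are uniformly equivalent, and interpolation shows that each $\nabla^jA$ with $j\ge1$ decays exponentially. So $X(\cdot,t)$ again converges smoothly to an immersion $X_T$, now exponentially fast.

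In both cases, $X_T$ is an embedding. To see this, choose $\delta\in(0,\frac\pi2)$ with $|k|\le\cot\delta$, and consider
\[
E_t(x,s):=\cos s\,X(x,t)-\sin s\,\nu(x,t)\,,\qquad|s|<\delta\,.
\]
For $y\ne x$ we have $\inner{E_t(x,s)}{X(x)-X(y)}=D(\cos s-k\sin s)>0$. So $X(x)$ is the unique point of $\Sigma_t$ nearest to $E_t(x,s)$, and $E_t$ is injective. The maps $E_t$ converge in $C^1$ to a map $E_T$ which is a local diffeomorphism near $M\times\{0\}$. If $X_T(x)=X_T(y)$ with $x\ne y$, then, for $t$ near $T$, the images under $E_t$ of disjoint neighbourhoods of $(x,0)$ and $(y,0)$ would both contain this point, contradicting injectivity.

If $T<\infty$, we could therefore continue the flow through embeddings from $X_T$. So $T=\infty$. Under the decay hypothesis, $X_T$ has $W=\cot R\,I$. Then $\cos R\,X_T-\sin R\,\nu$ is constant, and the image of $X_T$ is the geodesic sphere of radius $R$ about this point.
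\end{proof}

\subsection{The volume preserving flow}

Proposition \ref{prop:curvature} and Lemma \ref{lem:continuation} give $T=\infty$. Let $R$ be the radius of a ball of volume $|\Omega_0|$. By \eqref{eq:sandwich}, \eqref{eq:volume radius} and Theorem \ref{thm:gap},
\[
|\rho_i-R|\le w\le\e^{-nt}\tan w_0\,.
\]
As the principal curvatures are bounded, it follows that $|\kappa_i-\cot R|\le C\e^{-nt}$, and hence that $|h-H|\le2nC\e^{-nt}$. Lemma \ref{lem:continuation} now gives Theorem \ref{thm:main}(a). \qed

\medskip

The gap estimate also says when convexity returns. If $R<\frac\pi2$, then $\rout\le R+w<\frac\pi2$ as soon as $\e^{nt}>\tan w_0\tan R$, and $\Sigma_t$ is strictly convex from that time on.

\subsection{The unconstrained flow}

Now let $h\equiv0$. Suppose first that $\rin\le\frac\pi2\le\rout$ throughout $M\times[0,T)$. Then $|k|\le\tan w\le\e^{-nt}\tan w_0$. Lemma \ref{lem:continuation}, with $R=\frac\pi2$, shows that $T=\infty$ and that $\Sigma_t$ converges smoothly to a great sphere.

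Otherwise, after exchanging sides if necessary, $\rout(x_1,t_1)<\frac\pi2$ at some point. So $\Omega_{t_1}$ lies in a ball of radius less than $\frac\pi2$. Comparison with shrinking geodesic spheres shows that $T<\infty$ and that $\Omega_t$ remains in this ball. In particular, $\rin<\frac\pi2$ for $t\ge t_1$. Choose $\Lambda$ so that
\begin{equation}\label{eq:pinching}
\tan w<\Lambda\sin\rin
\end{equation}
at time $t_1$. This inequality persists. Indeed, at a first point of equality, the function $\tan\tilde w-\Lambda\sin\trin$ would vanish and be nonpositive nearby at earlier times. Using Proposition \ref{prop:inequalities}, together with the convexity of $\tan$ and the concavity of $\sin$ on $(0,\frac\pi2)$, we would obtain
\[
0\le\heat(\tan\tilde w-\Lambda\sin\trin)\le-(|A|^2+n)\tan w+\Lambda|A|^2\sin\rin=-n\tan w<0\,.
\]

By \eqref{eq:pinching}, $\rout\le(1+\Lambda)\rin$ for $t\ge t_1$. By \eqref{eq:volume radius}, $\max_M\rin\le\min_M\rout$ at each time. Therefore
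\[
\max_M\rout\le(1+\Lambda)^2\min_M\rin\,.
\]
Since $T<\infty$, Lemma \ref{lem:continuation} shows that $|k|$ is unbounded. But $k$ is bounded below, because $\rout\le\frac\pi2+w_0$ for $t\ge t_1$. So $\min_M\rin$ takes arbitrarily small values. At some time, then, $\rout<\frac\pi2$ everywhere, and $\Sigma_t$ is strictly convex. Closed, embedded, strictly convex hypersurfaces of the sphere contract to round points in finite time under mean curvature flow, by Huisken \cite{HuiskenRiem} when $n\ge2$ and by Gage \cite{Gage90} and Grayson \cite{Grayson} when $n=1$ (see also \cite[Theorem 1.1]{BLZ}). This proves Theorem \ref{thm:main}(b). \qed

\end{document}
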